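\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\underline{\bf #1:}\ }
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{On the undecidability of small data global existence\\
and of Lyapunov stability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}\ We study systems of semilinear wave equations in
three space dimensions with quadratic derivative nonlinearities, and prove that
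no algorithm decides from the coefficients whether small data give global
solutions. The same construction answers a question of Arnold: stability and
asymptotic stability of an equilibrium of a polynomial vector field are
undecidable, already in degree two and in a fixed dimension.

\section{Introduction and the main results}

This paper concerns the Cauchy problem
\begin{align}\label{nlw}
\left\{\begin{array}{ll}
\Box u=F(\pa u), & t>0,\ x\in\R^3,\\
u(0,x)=\varphi_0(x),\quad \pa_tu(0,x)=\varphi_1(x), & x\in\R^3,
\end{array}\right.
\end{align}
where $\Box=\pa_t^2-\Delta$, $\pa=(\pa_t,\nabla_x)$, the unknown $u$ is
$\R^N$-valued, and $F:\R^{4N}\to\R^N$ is a homogeneous quadratic polynomial.
We say that \emph{small data global existence} holds if, for each
$\varphi_0,\varphi_1\in C_0^\infty$, the data $(\eps\varphi_0,\eps\varphi_1)$
give a smooth solution on $[0,\infty)\times\R^3$ for all sufficiently small
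$\eps>0$. We write $r=|x|$, $\omega=x/r$ and $\jb{t}=\sqrt{1+t^2}$.

Quadratic terms are critical in three dimensions. John \cite{John} showed that
small data global existence fails for $\Box u=(\pa_tu)^2$, so some structure of
$F$ is needed. Following H\"ormander \cite{Ho}, one looks for it in the
\emph{profile equation}
\begin{align}\label{profile}
\frac{dU}{ds}=\frac12F(U,-\omega_1U,-\omega_2U,-\omega_3U),
\end{align}
which $r\pa_tu$ solves approximately along outgoing rays, with $s=\log r$.
The conditions studied in the literature fall into three groups.
\begin{itemize}
\item[{\bf (i)}] The null condition asks that the right-hand side of
\eqref{profile} vanish. Christodoulou \cite{Ch} and Klainerman \cite{Kl2}
proved that it is sufficient.
\item[{\bf (ii)}] Weaker algebraic sufficient conditions were found by Alinhac
\cite{Al}, by Katayama--Matoba--Sunagawa \cite{KMS} and by Keir \cite{Ke1}.
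\item[{\bf (iii)}] Other conditions refer to the solutions of \eqref{profile}.
The weak null condition of Lindblad--Rodnianski \cite{LR} asks that small
solutions be global and, together with their derivatives, grow at most
exponentially. Keir \cite{Ke2} proved global existence when small solutions are
bounded and remain so under exponentially decaying forcing.
\end{itemize}
Behind these works lies the problem of classifying the nonlinearities for which
small data global existence holds; see the introductions of \cite{Ka} and
\cite{Ke2}. One would like a necessary and sufficient condition which, like the
null condition, can be checked on the coefficients of $F$.

The corresponding question for ordinary differential equations is older. Having
shown that stability of an equilibrium has no algebraic criterion \cite{Ar1},
Arnold \cite{Ar2} asked in 1976 whether an algorithm can decide it for
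polynomial vector fields of fixed degree with rational coefficients.
Da Costa and Doria \cite{dCD} obtained undecidability when non-polynomial
elementary functions are allowed in the description of the field. For
polynomial fields, the closest results known to us are the NP-hardness theorems
of Ahmadi \cite{Ah} and Ahmadi--Majumdar--Tedrake \cite{AMT}. Undecidability is
also known for questions about one prescribed trajectory (\cite{GBC},
\cite{Tao}). Those constructions do not decide either problem, because both
require control of \emph{all} small solutions.

We show that both problems have a negative answer. Throughout, $\K$ is a
recursively enumerable subset of $\N$. A \emph{pencil} is a family of
polynomial maps $F_\ell=F^{(0)}+\ell F^{(1)}$, $\ell\in\N$, where $F^{(0)}$ and
$F^{(1)}$ have integer coefficients.

\begin{thm}\label{thm_wave}
There exist $N$ and a pencil of homogeneous quadratic maps
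$F_\ell:\R^{4N}\to\R^N$ for which \eqref{nlw} with $F=F_\ell$ has the following
properties.
\begin{itemize}
\item[$(1)$] Let $\ell\notin\K$. For each $R\ge1$ there is $\eps_0>0$ such that
all smooth data supported in $\{|x|\le R\}$ with
$\|\varphi_0\|_{H^9}+\|\varphi_1\|_{H^8}\le\eps_0$ give global smooth solutions.
\item[$(2)$] Let $\ell\in\K$. There are $\varphi\in C_0^\infty$ and positive
numbers $\eps_j\to0$ such that the solution with data $(0,\eps_j\varphi)$ has a
finite lifespan for every $j$.
\end{itemize}
\end{thm}

\begin{thm}\label{thm_ode}
There exist a pencil $f_\ell$ of homogeneous cubic vector fields and a pencil
$g_\ell$ of vector fields of degree two, with $g_\ell(0)=0$, which have the
following properties.
\begin{itemize}
\item[$(1)$] Let $\ell\notin\K$. All solutions of $X'=f_\ell(X)$ satisfy
$|X(t)|\le C|X(0)|$ for $t\ge0$, and the origin is asymptotically stable for
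$g_\ell$.
\item[$(2)$] Let $\ell\in\K$. There are solutions of $X'=f_\ell(X)$ with
arbitrarily small initial values which blow up in finite time, and the origin
is not Lyapunov stable for $g_\ell$.
\end{itemize}
\end{thm}

Now take for $\K$ a set which is not recursive. Theorem~\ref{thm_wave} shows
that, for some fixed $N$, no algorithm decides small data global existence for
\eqref{nlw}. Theorem~\ref{thm_ode} shows that, in some fixed dimension, no
algorithm decides Lyapunov stability or asymptotic stability for vector fields
of degree two.

\begin{rmk}
The degree of $g_\ell$ cannot be lowered, since both kinds of stability are
decidable for linear fields.
\end{rmk}

\begin{rmk}
A semialgebraic subset of $\R$ meets $\N$ in a finite or cofinite set. Hence
small data global existence cannot be characterized by finitely many polynomial
equations and inequalities in the coefficients, even if quantifiers over real
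variables are allowed. The weak null condition is undecidable as well; see
Remark~\ref{rmk_last}.
\end{rmk}

\begin{rmk}
Our starting point is the work of Li, Nishii, Sagawa and Sunagawa \cite{LNSS}
on weakly dissipative Schr\"odinger equations. They pass to a profile equation
with a parameter $\xi$, whose damping coefficient may degenerate like
$(\xi-\xi_0)^2$. Away from $\xi_0$ they obtain a decay bound which forgets the
initial amplitude, and they combine it with a crude bound valid for all $\xi$.
We apply this scheme to systems. In our profile equation the damping is a sum of
squares, it competes with a constant amplification, and its degenerate
parameters $\xi\in\R^k$ are the integer solutions of a Diophantine system.
Lemmas~\ref{lem_alt} and \ref{lem_damp} take the places of the classification of
non-negative polynomials and of Matsumura's lemma in \cite{LNSS}. The idea of
testing integrality of real parameters by oscillating functions goes back to
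Richardson \cite{Ri}.
\end{rmk}

\section{Proof}

There are five steps. The first two deal with ordinary differential equations
and give Theorem~\ref{thm_ode}. The other three give Theorem~\ref{thm_wave}.
The letter $C$ stands for positive constants which may depend on $\K$, $\ell$
and $R$.

\step{Step 1}
By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Ma}, there is a
polynomial $P$ with integer coefficients such that $\ell\in\K$ if and only if
$P(\ell,\cdot)$ has a zero in integers. Replace $\ell$ in $P$ by a new unknown
$n_1$, subject to $n_1=\ell$. Introduce one more unknown for each product needed
to build the monomials of $P$, and a last unknown
$n_k=1+n_1^2+\dots+n_{k-1}^2$. All equations now have degree at most two.
Homogenizing them, we obtain a pencil of quadratic forms $G_1,\dots,G_m$ in
$a=(a_0,\dots,a_k)$ such that
\begin{align}\label{dioph}
\ell\in\K\iff G_1(1,n)=\dots=G_m(1,n)=0\ \text{ for some } n\in\Z^k,
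\end{align}
and $G_m(a)=a_0a_k-a_0^2-\dots-a_{k-1}^2$.

Let $V=(a,b,\gamma,z,w)\in\R^{1+k}\times\R\times\R\times\C\times\C^k$, regarded
as a point of $\R^{3k+5}$. We denote by $V'=Q(V)$ the quadratic system
\begin{align}\label{core}
a'=0,\quad b'=\gamma'=0,\quad z'=ia_0z,\quad
w_j'=i(a_j+\re z)w_j\quad(1\le j\le k).
\end{align}
Since $V\cdot Q(V)=0$, its flow $\Phi_s$ is defined for all $s\in\R$ and
preserves $|V|$. Put
\[
G_0(V)=a_0^2-b^2-\gamma^2-|w|^2,\qquad H_j(V)=\gamma(\re w_j-\gamma),
\]
and write $G=(G_0,\dots,G_m)$, $H=(H_1,\dots,H_k)$ and $\Gamma=(G,H)$. The
vector $G$ is constant along the flow.

\begin{lem}\label{lem_alt}
$(1)$ If $\ell\notin\K$, there is $C$ such that every solution of \eqref{core}
with $\gamma\ne0$ has one of the following properties.
\begin{itemize}
\item[$({\bf a})$] $|G_i(V)|\ge\gamma^2/4$ for some $i\in\{0,\dots,m\}$.
\item[$({\bf b})$] $a_k\ne0$, and for some $j$ we have
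$\bigl|\gamma\int_{s_1}^{s_2}w_j\,ds\bigr|\le C|a_k|$ for all $s_1,s_2\in\R$.
\end{itemize}
$(2)$ If $\ell\in\K$, there is a point $V_*$ with $a_k\ge1$,
$\gamma=\gamma_*\in(0,1]$ and $G(V_*)=0$ such that
\begin{align}\label{resonant}
\Bigl|\int_0^s\Gamma(\Phi_\tau V_*)\,d\tau\Bigr|\le\frac{\gamma_*}{4}
\qquad(s\in\R).
\end{align}
\end{lem}

\begin{proof}
(1) Suppose that ({\bf a}) fails. The bound on $G_0$ gives
$a_0^2\ge\frac34\gamma^2+|w|^2>0$. Therefore $\xi=(a_1,\dots,a_k)/a_0$
satisfies $|G_i(1,\xi)|\le1/3$ for $1\le i\le m$. The case $i=m$ yields
$\xi_k\ge\frac23+\xi_1^2+\dots+\xi_{k-1}^2$, so that $a_k\neq0$ and
$1+|\xi|\le C\xi_k$.

Let $n\in\Z^k$ be a lattice point nearest to $\xi$, and choose $j$ for which
$\delta=|\xi_j-n_j|\le1/2$ is largest. By \eqref{dioph}, one of the integers
$G_i(1,n)$ is non-zero. For that $i$,
\[
\tfrac23\le|G_i(1,n)-G_i(1,\xi)|\le C(1+|\xi|)\delta\le C\xi_k\delta .
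\]
The function $\re z$ has period $L=2\pi/|a_0|$ and mean zero. Hence
$w_j(s+L)=e^{ia_jL}w_j(s)$, where $|1-e^{ia_jL}|=2|\sin\pi\xi_j|\ge4\delta$.
We split the interval of integration into full periods and a remainder, and sum
the geometric series. Since $|w_j|\le|a_0|$, we get
\[
\Bigl|\int_{s_1}^{s_2}w_j\,ds\Bigr|
\le L|w_j|\Bigl(1+\frac1{2\delta}\Bigr)\le\frac{2\pi}{\delta}
\le C\frac{|a_k|}{|a_0|}.
\]
As $|\gamma|\le2|a_0|$, this proves ({\bf b}).

(2) Take $n$ as in \eqref{dioph}, and set $a=(1,n)$ and $z(0)=1$. Then
$w_j(s)=w_j(0)e^{i(n_js+\sin s)}$. The mean of the exponential over a period is
the Bessel value $J_{-n_j}(1)$. It is non-zero, being the sum of an alternating
series whose terms strictly decrease in modulus. For small $\gamma>0$ put
$w_j(0)=\gamma/J_{-n_j}(1)$ and $b=(1-\gamma^2-|w|^2)^{1/2}$. Then $G=0$, while
$H$ is $2\pi$-periodic, has mean zero, and is $O(\gamma^2)$. So
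\eqref{resonant} holds when $\gamma=\gamma_*$ is small enough.
\end{proof}

\step{Step 2}
We turn this alternative into a statement about damping. It is essential that
the following bound does not involve $Y(0)$.

\begin{lem}\label{lem_damp}
Let $\ell\notin\K$. Every solution of
\begin{align}\label{VY}
V'=Q(V),\qquad Y'=\Gamma(V)
\end{align}
satisfies $\displaystyle\int_0^s(\gamma^2-|Y|^2)\,d\tau\le C|V(0)|$ for all
$s\ge0$.
\end{lem}

\begin{proof}
We may assume $\gamma\ne0$. In both cases of Lemma~\ref{lem_alt}(1), some
component of $Y(\tau)$ equals $c_0+c_1\tau+\theta(\tau)$, with
$|c_1|\ge\gamma^2/4$ and $|\theta|\le B:=C|V(0)|$. We may take $B\ge|\gamma|$.
Whatever $c_0$ is, $\int_0^s(c_0+c_1\tau)^2d\tau\ge c_1^2s^3/12$. Thus
\[
\int_0^s(\gamma^2-|Y|^2)\,d\tau\le2B^2s-\frac{\gamma^4s^3}{384},
\]
which is negative if $\gamma^2s\ge28B$. For the remaining $s$, the trivial
bound $\gamma^2s$ is at most $28B$.
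\end{proof}

Lemma~\ref{lem_damp} will be used for the wave equation. For
Theorem~\ref{thm_ode} the auxiliary variables must also stay bounded. We
therefore consider the homogeneous cubic system
\begin{align}\label{cubic}
V'=a_kQ(V),\qquad Y_i'=32\gamma G_i(V)-Y_i^3,\qquad
W_j'=\gamma H_j(V)-\gamma^2W_j,
\end{align}
where $0\le i\le m$ and $1\le j\le k$. We abbreviate it as $X'=A(X)$ with
$X=(V,Y,W)$, and introduce the damping coefficient
\[
p(X)=|Y|^2+|W|^2-\gamma^2 .
\]

\begin{lem}\label{lem_cubic}
All solutions of \eqref{cubic} satisfy $|X(s)|\le C|X(0)|$ for $s\ge0$. If
$\ell\notin\K$, they also satisfy $\int_0^sp(X)\,d\tau\ge-C$. If $\ell\in\K$,
the solution starting at $(V_*,0,0)$ satisfies $p(X(s))\le-\frac34\gamma_*^2$
for $s\ge0$.
\end{lem}

\begin{proof}
We have $V(s)=\Phi_{a_ks}V(0)$ and
\[
|Y_i(s)|\le\max\{|Y_i(0)|,|32\gamma G_i|^{1/3}\},\qquad
|W_j(s)|\le\max\{|W_j(0)|,|w_j|+|\gamma|\}.
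\]
This gives the first assertion.

Let $\ell\notin\K$. Since $p\ge-\gamma^2$, we may assume $\gamma\ne0$. In case
({\bf a}), $Y_i$ solves a scalar autonomous equation and is therefore monotone.
Moreover $|Y_i'|\ge7|\gamma|^3$ whenever $|Y_i|\le|\gamma|$. So the set where
$p<0$ has measure at most $2/(7\gamma^2)$, and $\int_0^sp\,d\tau\ge-2/7$.

In case ({\bf b}), let $s_1$ and $s_2$ be the first and last times in $[0,s]$
at which $|W_j|\le|\gamma|$. We have $p\ge0$ on the rest of $[0,s]$ outside
$[s_1,s_2]$, and on all of $[0,s]$ if there are no such times. The equation for
$W_j$ gives
\[
\int_{s_1}^{s_2}\gamma(\gamma+W_j)\,d\tau
=\gamma\int_{s_1}^{s_2}\re w_j\,d\tau-\frac{W_j(s_2)-W_j(s_1)}{\gamma}\le C.
\]
Here the factor $|a_k|$ in ({\bf b}) has been cancelled by the change of time.
It remains to note that $p\ge W_j^2-\gamma^2\ge-2\gamma(\gamma+W_j)$.

Finally let $\ell\in\K$ and $X(0)=(V_*,0,0)$. Then $Y=0$ and
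$W(s)=\gamma_*\int_0^se^{-\gamma_*^2(s-\tau)}H(V(\tau))\,d\tau$. Integration by
parts, \eqref{resonant} and $a_k\ge1$ give $|W|\le\gamma_*^2/2\le\gamma_*/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_ode}]
Put $f_\ell(X)=A(X)-p(X)X$, and for $c\in\{0,1\}$ consider
\begin{align}\label{quintic}
\frac{dX}{dt}=f_\ell(X)-c|X|^4X .
\end{align}
Let $X_0(s)$ solve \eqref{cubic}. By homogeneity, $X=\lambda(s)X_0(s)$ solves
\eqref{quintic} provided that $\lambda>0$ and
\[
\frac{d\lambda}{ds}=-p(X_0)\lambda-c|X_0|^4\lambda^3,\qquad
t=\int_0^s\frac{d\tau}{\lambda(\tau)^2}.
\]

Let $\ell\notin\K$ and $\lambda(0)=1$. Lemma~\ref{lem_cubic} gives
$\lambda\le C$, so $t$ ranges over $[0,\infty)$, and
\[
|X(t)|\le C|X(0)|\exp\Bigl(-c\int_0^t|X(t')|^4\,dt'\Bigr).
\]
This is the required bound for $c=0$, and it gives stability for $c=1$. For
$c=1$ we also have $X(t)\to0$. If $\int_0^\infty|X|^4dt=\infty$, this follows
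from the last display. Otherwise it follows from the uniform continuity of $X$.

Let $\ell\in\K$ and $X_0(0)=(V_*,0,0)$, so that $1\le|X_0|\le C$. Let
$\lambda(0)>0$ be arbitrarily small. For $c=0$, $\lambda$ grows at least
exponentially in $s$, and $X$ blows up at a finite $t$. For $c=1$, we have
$\lambda'\ge\lambda(\frac34\gamma_*^2-C\lambda^2)$. Thus $\lambda$ reaches a
positive level independent of $\lambda(0)$, and the origin is unstable.

It remains to lower the degree of \eqref{quintic} with $c=1$. We use the
classical lifting by monomials, with stabilizing terms as in \cite{CP}.
Introduce a variable $x_\alpha$ for each multi-index with $1\le|\alpha|\le5$.
The derivative of $X^\alpha$ along \eqref{quintic} is a combination of monomials
of degrees between $3$ and $9$. Factor each such monomial, once and for all,
into two monomials of degrees between $1$ and $5$. This produces quadratic forms
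$B_\alpha$ with $dX^\alpha/dt=B_\alpha\bigl((X^\beta)_\beta\bigr)$. For
$|\alpha|\ge2$ fix a splitting $\alpha=\alpha'+\alpha''$ into non-zero
multi-indices. Define $g_\ell$ by
\[
x_\alpha'=B_\alpha(x)\quad(|\alpha|=1),\qquad
x_\alpha'=B_\alpha(x)-x_\alpha+x_{\alpha'}x_{\alpha''}\quad(|\alpha|\ge2).
\]
Its linear part is $\mathrm{diag}(0,-I)$. The graph $\{x_\alpha=X^\alpha\}$ is
invariant, is tangent at the origin to the kernel of the linear part, and
carries the flow \eqref{quintic}. It is thus a center manifold. The reduction
principle \cite[Theorem~8.2]{Kh} states that, when no eigenvalue has positive
real part, asymptotic stability or instability on a center manifold implies the
same property for the full system. This completes the proof.
\end{proof}

\step{Step 3}
The system in Theorem~\ref{thm_wave} has the unknown $u=(v,y,\zeta,h)$, with
values in $\R^{3k+5}\times\R^{1+m+k}\times\R\times\R$. It reads
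\begin{align}\label{system}
\left\{\begin{array}{l}
\Box v=2Q(\pa_tv),\\
\Box y=2\Gamma(\pa_tv),\\
\Box\zeta=2\gamma(\pa_tv)^2-2|\pa_ty|^2,\\
\Box h=2\,\pa_t\zeta\,\pa_th+(\pa_th)^2-|\nabla h|^2,
\end{array}\right.
\end{align}
where $\gamma(V)$ is the $\gamma$-component of $V$. Nirenberg's substitution
$\psi=e^{-h}-1$ (see \cite{Kl1}) changes the last equation into
\begin{align}\label{psi}
\Box\psi=2\,\pa_t\zeta\,\pa_t\psi .
\end{align}
If $v$ is global, then so are $y$, $\zeta$ and $\psi$, since they solve linear
equations. In that case \eqref{system} has a global solution if and only if
$\psi>-1$ everywhere.

In this step $\ell$ is arbitrary. The data of $(v,y,\zeta)$ are smooth, are
supported in $\{|x|\le R\}$, and have norm at most $\eps$ in $H^9\times H^8$.
Let $Z$ denote the translations, rotations, Lorentz boosts and the scaling
field $t\pa_t+r\pa_r$. Set $|f|_j=\sum_{|\alpha|\le j}|Z^\alpha f|$ and
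$\|f(t)\|_j=\bigl\||f(t,\cdot)|_j\bigr\|_{L^2}$, with $|f|_{-1}=0$. For $f$
supported in $\{r\le t+R\}$,
\begin{align}\label{KS}
|\pa f|_j\le\frac{C\|\pa f(t)\|_{j+2}}{\jb{t}\jb{t-r}^{1/2}},\qquad
|f|_j\le\frac{C\|\pa f(t)\|_{j+2}}{\jb{t}^{1/2}} .
\end{align}
The first bound is the Klainerman--Sobolev inequality \cite[Chapter~6]{Ho}. The
second follows from it by integration in $r$.

Let $\Lambda=\{t\ge0,\ (1+t)/2\le r\le t+R\}$. By a \emph{ray} we mean a maximal
half-line in $\Lambda$ on which $r-t$ and $\omega$ are constant. It starts on
$\{t=0\}$ or on $\{r=(1+t)/2\}$, at some radius $r_0\ge1/2$. We parametrize it
by $s=\log(r/r_0)$, so that $d/ds=r(\pa_t+\pa_r)$ and $e^s\le2r$. Note that $r$
is comparable to $\jb{t}$ in $\Lambda$, and that $\jb{t-r}$ is comparable to
$\jb{t}$ when $r\le(1+t)/2$. For $f^\sharp=\frac12(\pa_t-\pa_r)(rf)$ we have
\begin{align}\label{sharp}
\begin{gathered}
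\frac{df^\sharp}{ds}=\frac{r^2}{2}\Box f+\frac12\Delta_\omega f,\\
|r\pa_tf-f^\sharp|\le C|f|_1,\qquad r|\pa f|\le C(|f^\sharp|+|f|_1).
\end{gathered}
\end{align}
Here $\Delta_\omega$ is the spherical Laplacian, so $|\Delta_\omega f|\le C|f|_2$.
The two inequalities follow from $(t+r)|(\pa_t+\pa_r)f|\le C|f|_1$ and the bound
of $r$ times the angular gradient by the rotations.

The equation for $v$ belongs to the class treated in \cite{KMS}. We follow the
method of that paper to obtain the estimates in the form we need. Fix
$\kappa=1/100$.

\begin{lem}\label{lem_apriori}
If $\eps$ is small, then $v$ is global, $|\pa v|\le C\eps\jb{t}^{-1}$, and
\[
\|\pa v(t)\|_8\le C\eps\jb{t}^{\kappa},\quad
\|\pa y(t)\|_8\le C\eps\jb{t}^{2\kappa},\quad
\|\pa\zeta(t)\|_8\le C\eps\jb{t}^{4\kappa}.
\]
\end{lem}

\begin{proof}
Assume $\|\pa v(t)\|_8\le B\jb{t}^\kappa$ on $[0,T)$, where $B\le1$. The
constants below are independent of $B$ and $T$. By \eqref{KS}, we have
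$|\pa v|_4\le CB\jb{t}^{-1}$ outside $\Lambda$ and $|v|_6\le CBe^{-s/3}$ on each
ray. The quantities $S_j=\sum_{|\alpha|\le j}|(Z^\alpha v)^\sharp|$, $j\le4$,
are at most $CB$ at $s=0$. By \eqref{KS} and \eqref{sharp}, $V=v^\sharp$
satisfies
\[
|V'-Q(V)|\le|Q(r\pa_tv)-Q(V)|+C|v|_2\le CBe^{-s/3}.
\]
Since $V\cdot Q(V)=0$, we obtain $|V|\le CB$, and hence
$|\pa v|\le CB\jb{t}^{-1}$.

For $1\le j\le4$ and $|\alpha|\le j$ we have
$|\Box Z^\alpha v|\le C(|\pa v||\pa v|_j+|\pa v|_{j-1}^2)$. So \eqref{sharp}
gives
\[
S_j'\le CBS_j+CS_{j-1}^2+CBe^{-s/3}
\]
almost everywhere. Induction on $j$ yields $S_j\le CBe^{CBs}$. Therefore
$|\pa v|_4\le CB\jb{t}^{CB-1}$.

For $|\alpha|\le j\le8$ we have
$|\Box Z^\alpha v|\le C(|\pa v||\pa v|_j+|\pa v|_4|\pa v|_{j-1})$. The energy
inequality gives
\[
\|\pa v(t)\|_j\le C\eps+CB\int_0^t
\Bigl(\frac{\|\pa v(\tau)\|_j}{\jb{\tau}}
+\frac{\|\pa v(\tau)\|_{j-1}}{\jb{\tau}^{1-CB}}\Bigr)d\tau .
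\]
By Gronwall's lemma and induction, $\|\pa v(t)\|_8\le C_1\eps\jb{t}^{CB}$. We
choose $B=2C_1\eps$ and take $\eps$ so small that $CB\le\kappa$. This improves
the assumed bound, so $v$ is global and satisfies the stated estimates.

Finally, \eqref{KS} gives $\|\Box y\|_8\le C\eps^2\jb{t}^{2\kappa-1}$, and the
energy inequality proves the bound for $y$. In the same way
$\|\Box\zeta\|_8\le C\eps^2\jb{t}^{4\kappa-1}$, which proves the bound for
$\zeta$.
\end{proof}

We can now express the coefficient in \eqref{psi} through the profile equation.

\begin{lem}\label{lem_profile}
Let $\eps$ be small. For each ray there is a solution $(\tilde V,\tilde Y)$ of
\eqref{VY} with $|\tilde V(0)|\le C\eps$ such that, on the ray,
\begin{align}\label{coefficient}
\Bigl|r\pa_t\zeta-\int_0^s\bigl(\gamma(\tilde V)^2-|\tilde Y|^2\bigr)d\tau\Bigr|
\le C\eps .
\end{align}
The vector $\tilde V(0)$ is determined by $v^\sharp$ on the ray and depends
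continuously on the data. If the data are radial, then
$|\tilde V-v^\sharp|+|\tilde Y-y^\sharp|\le C\eps^2$ at $s=0$.
\end{lem}

\begin{proof}
Put $V=v^\sharp$ and $Y=y^\sharp$. By Lemma~\ref{lem_apriori}, \eqref{KS} and
\eqref{sharp}, the functions $V$, $Y$ and $\zeta^\sharp$ are $O(\eps)$ at $s=0$,
and
\[
V'=Q(V)+\rho_1,\quad Y'=\Gamma(V)+\rho_2,\quad
(\zeta^\sharp)'=\gamma(V)^2-|Y|^2+\rho_3 .
\]
The remainders consist of angular terms, which are $O(\eps r^{4\kappa-1/2})$,
and of the errors made in replacing $r\pa_tv$, $r\pa_ty$ by $V$, $Y$, which are
$O(\eps^2r^{4\kappa-1/2})$. Hence $|\rho_i|\le C\bar\eps e^{-s/3}$, where
$\bar\eps=\eps$ in general and $\bar\eps=\eps^2$ for radial data. We also have
$|V|\le C\eps$ and $|Y|\le C\eps(1+s)$.

Since $\Phi_s$ preserves the norm, $\|D\Phi_s(V)\|\le e^{C|V||s|}$. The identity
\[
\frac{d}{ds}\Phi_{-s}(V(s))=D\Phi_{-s}(V(s))\rho_1(s)
\]
shows that $\Phi_{-s}(V(s))$ has a limit $V^+$, from which it differs by at most
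$C\bar\eps e^{(C\eps-1/3)s}$. The convergence is uniform in the data, so $V^+$
depends continuously on them. Define
\[
\tilde V(s)=\Phi_sV^+,\qquad
\tilde Y(s)=Y(s)+\int_s^\infty\bigl(\Gamma(V)-\Gamma(\tilde V)+\rho_2\bigr)d\tau .
\]
For small $\eps$ we have $|V-\tilde V|\le C\bar\eps e^{-s/4}$, and then
$|Y-\tilde Y|\le C\bar\eps e^{-s/4}$. The pair $(\tilde V,\tilde Y)$ solves
\eqref{VY}. Integrating the equation for $\zeta^\sharp$ and using
$|r\pa_t\zeta-\zeta^\sharp|\le C\eps$, we obtain \eqref{coefficient}.
\end{proof}

\step{Step 4}
We prove Theorem~\ref{thm_wave}(1). Let $\ell\notin\K$, and let the data of $h$
satisfy the same assumptions as the other data. In $\Lambda$ we combine
\eqref{coefficient} with Lemma~\ref{lem_damp}, and outside $\Lambda$ we use
\eqref{KS}. The result is the one-sided bound
\[
\pa_t\zeta(t,x)\le C\eps\jb{t}^{-1}\qquad(t\ge0,\ x\in\R^3).
\]
No matching lower bound is needed, because the negative part of $\pa_t\zeta$
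dissipates energy in \eqref{psi}. For $|\alpha|=j\le2$,
\[
|\Box Z^\alpha\psi-2\,\pa_t\zeta\,\pa_tZ^\alpha\psi|
\le C|\pa\zeta|_2|\pa\psi|_{j-1}\le C\eps\jb{t}^{4\kappa-1}|\pa\psi|_{j-1}.
\]
Using $\pa_tZ^\alpha\psi$ as a multiplier, we get
\[
\|\pa\psi(t)\|_j\le C\eps+C\eps\int_0^t
\Bigl(\frac{\|\pa\psi(\tau)\|_j}{\jb{\tau}}
+\frac{\|\pa\psi(\tau)\|_{j-1}}{\jb{\tau}^{1-4\kappa}}\Bigr)d\tau .
\]
For small $\eps$ this gives $\|\pa\psi(t)\|_j\le C\eps\jb{t}^{(4j+1)\kappa}$ for
$j=0,1,2$. By \eqref{KS}, $|\psi|\le C\eps\jb{t}^{9\kappa-1/2}<1$. Hence
$h=-\log(1+\psi)$ is global and smooth.

\step{Final step}
We prove Theorem~\ref{thm_wave}(2). Let $\ell\in\K$ and $R=4$. We first choose
the data of $v$ so that, for each amplitude in a sequence $\eps_j\to0$, one ray
carries exactly the solution found in Lemma~\ref{lem_alt}(2).

Put $\sigma_j=2+2^{-j}$ for $j\ge0$. Take $\chi_0\in C_0^\infty((1,4))$ equal to
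$1$ on $[2,3]$. For $j\ge1$ take
$\chi_j\in C_0^\infty((\sigma_{j+1},\sigma_{j-1}))$ with $\chi_j(\sigma_j)=1$.
Consider
\[
\Xi(r)=\chi_0(r)V_*+\sum_{j\ge1}\chi_j(r)\theta_j,\qquad
|\theta_j|\le\delta_j:=\frac{2^{-j}}{\|\chi_j\|_{C^{j+8}}} .
\]
For every choice of the vectors $\theta_j$, the function $\Xi$ is smooth and has
a uniformly bounded $C^8$ norm. We give $v$ the data $(0,2\eps\Xi(r)/r)$, and we
give $y$ and $\zeta$ zero data. Step~3 applies with $C\eps$ in place of $\eps$.
On a ray with $r-t=\sigma_j$ we have $v^\sharp=\eps(V_*+\theta_j)$ at $s=0$. By
Lemma~\ref{lem_profile},
\[
\eps^{-1}\tilde V(0)-V_*=\theta_j+O(\eps),\qquad \tilde Y(0)=O(\eps^2).
\]
By finite propagation speed, $\tilde V(0)$ does not depend on $\theta_i$ for
$i>j$.

Suppose that $\theta_1,\dots,\theta_{j-1}$ have been chosen. If
$\eps=\eps_j\le\delta_j$ is small enough, the continuous map
$\theta_j\mapsto\theta_j+V_*-\eps_j^{-1}\tilde V(0)$ sends the ball
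$\{|\theta_j|\le\delta_j\}$ into itself. We take for $\theta_j$ a fixed point,
which exists by Brouwer's theorem. This defines $\Xi$ and the sequence $\eps_j$
inductively. For the amplitude $\eps_j$, on $r-t=\sigma_j$, we now have
$\tilde V(s)=\eps_j\Phi_{\eps_js}V_*$. By \eqref{resonant},
$|\tilde Y|\le\eps_j\gamma_*/4+C\eps_j^2\le\eps_j\gamma_*/2$. So
\eqref{coefficient} gives
\begin{align}\label{growth}
r\pa_t\zeta\ge\tfrac34\eps_j^2\gamma_*^2\log(r/\sigma_j)-C\eps_j
\qquad\text{on } r-t=\sigma_j .
\end{align}

Let $\mathcal D$ be the Fr\'echet space of smooth real functions supported in
$\{|x|\le4\}$. For $g\in\mathcal D$, let $\psi_j[g]$ be the solution of
\eqref{psi} with data $(0,g)$, where $\zeta$ corresponds to the amplitude
$\eps_j$.

\begin{lem}\label{lem_amplify}
For each $j$ there is a family $g_T\in\mathcal D$ such that $g_T\to0$ in
$\mathcal D$ and $\sup_{t,x}|\psi_j[g_T]|\to\infty$ as $T\to\infty$.
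\end{lem}

\begin{proof}
Write $\sigma=\sigma_j$ and $\mu(t,r)=\pa_t\zeta$. By Lemma~\ref{lem_apriori}
and \eqref{KS}, $|\mu|+|\pa_r\mu|\le C$. By \eqref{growth},
\[
E(t)=\exp\int_0^t\mu(\tau,\tau+\sigma)\,d\tau
\]
grows faster than every power of $t$. Fix a non-zero
$\chi\in C_0^\infty((0,1))$ with $0\le\chi\le1$. For large $T$ put
$\eta=T^{-2}$, $g=2r^{-1}\chi((\sigma-r)/\eta)$ and $\Psi=r\psi_j[g]$. The
functions $P_\pm=\frac12(\pa_t\pm\pa_r)\Psi$ satisfy
\[
(\pa_t+\pa_r)P_-=(\pa_t-\pa_r)P_+=\mu(P_++P_-).
\]
Both equal $\chi((\sigma-r)/\eta)$ at $t=0$, and both vanish for $r-t\ge\sigma$.

Let $M$ be the maximum of $(|P_+|+|P_-|)/E$ on the strip
$\{0\le t\le T,\ \sigma-\eta\le r-t\le\sigma\}$. An incoming characteristic,
followed backward from a point of the strip, reaches $\{r-t=\sigma\}$ or
$\{t=0\}$ within time $\eta/2$. During this time $E$ changes by a factor of at
most $2$. Hence
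\[
|P_+|/E\le2\cdot\mathbf 1_{\{t\le\eta\}}+C\eta M .
\]
In the strip we have $|\mu(t,r)-\mu(t,t+\sigma)|\le C\eta$, so that
$|(\pa_t+\pa_r)(P_-/E)|\le C\eta M+C|P_+|/E$. Integration gives
\[
\Bigl|\frac{P_-}{E}-\chi\Bigl(\frac{\sigma+t-r}{\eta}\Bigr)\Bigr|
\le C\eta(1+TM).
\]
These bounds imply $M\le3+C\eta(1+TM)$, and so $M\le4$ for large $T$. Since
$-\pa_r\Psi=P_--P_+$, it follows that
\[
\Psi(T,T+\sigma-\eta)=\eta E(T)\Bigl(\int_0^1\chi+O(T^{-1})\Bigr).
\]
Thus $\sup|\psi_j[g]|\ge C^{-1}T^{-3}E(T)$, whereas the derivatives of $g$ of
order $n$ are $O(T^{2n})$. The functions $g_T=E(T)^{-1/2}g$ have both required
properties.
\end{proof}

By Lemma~\ref{lem_amplify}, for each $j$ the continuous linear functionals
$g\mapsto\psi_j[g](t,x)$ are not equicontinuous on $\mathcal D$. The
Banach--Steinhaus theorem shows that the set of $g$ with $\psi_j[g]$ bounded is
meager. By Baire's theorem there is a single $g\in\mathcal D$ for which every
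$\psi_j[g]$ is unbounded. Replacing $g$ by $-g$ if necessary and passing to a
subsequence, we may assume that every $\psi_j[g]$ is unbounded from below.

Set $\varphi=(2\Xi(r)/r,\,0,\,0,\,-g)$. If \eqref{system} had a global solution
with data $(0,\eps_j\varphi)$, then $e^{-h}=1+\eps_j\psi_j[g]$ would hold
everywhere. This is impossible, because the right-hand side takes negative
values. Theorem~\ref{thm_wave} is proved. \qed

\begin{rmk}\label{rmk_last}
The profile equation \eqref{profile} of \eqref{system} consists of \eqref{VY}
and
\[
U_\zeta'=\gamma^2-|Y|^2,\qquad U_h'=U_\zeta U_h .
\]
Let $\ell\notin\K$, and let the initial values be $O(\eps)$. Then
$U_\zeta\le C\eps$ by Lemma~\ref{lem_damp}, so the solution and its derivatives
with respect to the initial values grow at most exponentially. If $\ell\in\K$,
the initial value $\eps(V_*,0,0,1)$ gives
$U_h\ge\eps\exp(\eps^2\gamma_*^2s^2/4)$. Hence $F_\ell$ satisfies the weak null
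condition exactly when $\ell\notin\K$, and that condition is undecidable too.

The dimensions in our theorems come from a Diophantine representation of $\K$,
and we have not tried to make them small. Our argument also leaves open whether
Lyapunov stability is decidable for \emph{homogeneous} quadratic fields.
\end{rmk}

\end{document}
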